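\documentclass[12pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsthm,amsmath,amssymb,mathrsfs}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[colorlinks,linkcolor=blue,citecolor=purple]{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{question}[theorem]{Question}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand*{\QQ}{\mathbb Q}
\newcommand*{\ZZ}{\mathbb Z}
\newcommand*{\RR}{\mathbb R}
\newcommand*{\FF}{\mathbb F}
\newcommand*{\PP}{\mathbb P}
\newcommand*{\an}{\mathrm{an}}
\newcommand*{\HH}{\mathscr H}
\newcommand*{\cR}{\mathcal R}
\newcommand*{\cC}{\mathcal C}
\newcommand*{\cV}{\mathcal V}
\newcommand*{\cX}{\mathcal X}
\newcommand*{\cY}{\mathcal Y}
\newcommand*{\cZ}{\mathcal Z}
\newcommand*{\CHW}{\widetilde{\mathrm{CH}}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\SL}{SL}
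\DeclareMathOperator{\Um}{Um}
\DeclareMathOperator{\Ov}{Ov}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\coker}{coker}
\title{Combing hedgehogs over local and global fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
  Zannier asked whether the algebraic $2$-sphere over $\QQ_2$ carries a
  nowhere vanishing vector field. It does, and there are now general
  criteria for affine quadrics. We study the same question for
  arbitrary smooth affine varieties.

  Over a $p$-adic field we prove a Poincar\'e--Hopf theorem. Such a
  vector field exists if and only if the top Chern class vanishes
  together with finitely many indices, which are attached to compact
  ``ovals'' in the Berkovich space.

  Over a number field we prove the Hasse principle for varieties with
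  vanishing top Chern class and smooth divisor at infinity. Explicit
  hypersurfaces show that ovals do obstruct for every $p$, and that the
  Hasse principle fails without a condition at infinity.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{The combing problem of Zannier beyond quadrics}
Let $k$ be a field of characteristic $0$, and let $X$ be a smooth affine
$k$-variety of pure dimension $d\ge2$. We say that $X$ \emph{can be
combed} if its tangent bundle $T_X$ has a section without zeros in
$X(\bar k)$. For the sphere $x^2+y^2+z^2=1$ this means that the row
$(x,y,z)$ can be completed to a matrix of determinant $1$ over the
coordinate ring.

Zannier combed this sphere over $\QQ_p$ for odd $p$ and asked about
$\QQ_2$. Ananyevskiy and Levine \cite{AL} proved that it can be combed
exactly over the fields of Stufe at most $4$, and M\"uller \cite{Mu}
found explicit matrices. Ananyevskiy and Fasel \cite{AnF} recently
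obtained criteria for general affine quadrics. So the sphere is no
hairy ball over any $p$-adic field. This leaves open what takes the
place of the Hairy Ball Theorem there.

\begin{question}\label{que}
  Which smooth affine varieties can be combed over a $p$-adic field?
  Over a number field, does it suffice to comb over every completion?
\end{question}

The answer is known for the archimedean fields. Over $\mathbb C$ the
only obstruction is the top Chern class in $\CH_0(X)$, by a theorem of
Murthy \cite{Mur}. Over $\RR$ one has to add the Euler characteristics
of the compact components of $X(\RR)$, by the work of Bhatwadekar, Das
and Mandal \cite{BDM}. Note that $c_d(T_X)=0$ for hypersurfaces and
complete intersections in affine space, as $T_X$ is then stably free.

We work with a vector bundle $E$ of rank $d$ which is \emph{relatively
oriented}. That is, $\det E\otimes\omega_X$ is identified with the
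square of a line bundle. The tangent bundle always has such a
structure. Let $s$ be a section of $E$ with simple zeros; such sections
exist by Bertini's theorem. At each zero $x$ the Jacobian determinant
of $s$ is a well-defined square class $J_x\in k(x)^*/k(x)^{*2}$.

\subsection{Nowhere vanishing vector fields over $p$-adic fields}
Let $k$ be a finite extension of $\QQ_p$. Let $X^\an$ be the Berkovich
space of $X$, and let $\HH(\xi)$ be the completed residue field of a
point $\xi$. On the topological space $X^\an$ consider the sheaf
$\cR_n$ associated with $W\mapsto H^1_{\text{\'et}}(W,\ZZ/n)$. Its stalk
at $\xi$ is $H^1(\HH(\xi),\ZZ/n)$, see \cite[4.2.4]{B93}. Write
\[
  \Ov_n(X)=H^0_c(X^\an,\cR_n)
\]
for the group of sections with compact support. We call the elements of
$\Ov_2(X)$ \emph{ovals}. Thus an oval is a compactly supported section
of the sheaf $\cR_2=\mathcal O^*/\mathcal O^{*2}$ of units modulo
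squares. Over $\RR$ the same definition gives the unions of compact
components of $X(\RR)$, hence the name.

An oval $\chi$ has a value $\chi_x\in k(x)^*/k(x)^{*2}$ at each closed
point $x$. Define the \emph{index} of $E$ on $\chi$, an element of the
Witt ring $W(k)$, by
\[
  \ind_\chi(E)=\sum_{s(x)=0}\Tr_{k(x)/k}
  \bigl(\langle J_x\rangle\otimes\langle1,-\chi_x\rangle\bigr).
\]
Over $\RR$ this is twice the usual sum of indices of $s$ on the oval.

\begin{theorem}\label{local}
  Let $X$ be a smooth affine variety of dimension $d\ge2$ over a
  $p$-adic field, and let $E$ be a relatively oriented bundle of rank
  $d$. There are only finitely many ovals, and $\ind_\chi(E)$ does not
  depend on $s$. The bundle $E$ has a nowhere vanishing section if and
  only if
  \[
    c_d(E)=0\qquad\text{and}\qquad \ind_\chi(E)=0
    \text{ for every oval }\chi.
  \]
\end{theorem}

The prime $2$ is allowed, and nothing is assumed about the reduction of
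$X$. The method also applies to unimodular rows.

\begin{corollary}\label{cor}
  Let $X$ be as in Theorem \ref{local}.
  \begin{itemize}
  \item[(a)] If $\Ov_2(X)=0$, then every bundle $E$ of rank $d$ with
    $c_d(E)=0$ has a nowhere vanishing section, whatever its
    determinant.
  \item[(b)] The number of isomorphism classes of stably free modules
    of rank $d$ on $X$ is finite, and at most $|\Ov_{d!}(X)|$.
  \item[(c)] Suppose that $X=\bar X\setminus D$, where $\bar X$ and $D$
    are smooth and projective with good reduction. Then $\Ov_n(X)=0$
    for all $n$. In particular, every unimodular row of length $d+1$ on
    $X$ can be completed to a matrix in $\SL_{d+1}$.
  \end{itemize}
\end{corollary}

\subsection{Nowhere vanishing vector fields over number fields}
Write $X_v$ and $E_v$ for the base change to a completion $k_v$.

\begin{theorem}\label{hasse}
  Let $k$ be a number field. Let $X=\bar X\setminus D$ be affine of
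  dimension $d\ge2$, with $\bar X$ smooth and projective. Assume that
  \begin{itemize}
  \item[(a)] $D$ is a smooth divisor, or
  \item[(b)] $d\ge3$, and $D$ is a divisor with simple normal crossings
    over $k$ whose dual complex $\Delta$ satisfies
    $H_2(\Delta,\ZZ/2)=0$.
  \end{itemize}
  Let $E$ be a relatively oriented bundle of rank $d$ on $X$ with
  $c_d(E)=0$. If $E_v$ has a nowhere vanishing section for every place
  $v$, then so has $E$.
\end{theorem}

For instance, take a smooth affine hypersurface of dimension at least
$2$ whose leading form is nonsingular. It can be combed over $k$ if and
only if it can be combed over every $k_v$. By Corollary \ref{cor}, only
the real places and the places of bad reduction have to be checked.

The next theorem shows that neither the indices in Theorem \ref{local}
nor the hypothesis at infinity in Theorem \ref{hasse} can be dropped.
For $a\in k^*$ define forms $P_{a,j}$ of degree $2^j$ by
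\[
  P_{a,0}=x_0,\qquad P_{a,j}=P_{a,j-1}^2-a\,x_j^{2^j}.
\]
\begin{theorem}\label{examples}
  Let $d\ge2$ be even.
  \begin{itemize}
  \item[(a)] Let $a\in k^*$ be a nonsquare, and suppose that
    $-c\in k^*$ is not a norm from $k(\sqrt a)$. Then the hypersurface
    $P_{a,d}=c$ cannot be combed over $k$.
  \item[(b)] The hypersurface $P_{13,d}\,P_{17,d}\,P_{221,d}=5$ can be
    combed over $\RR$ and over every $\QQ_p$, but not over $\QQ$.
  \end{itemize}
\end{theorem}
For $d=2$, part (a) concerns the surface $(x^2-ay^2)^2-az^4=c$. For
$k=\RR$, $a=-1$, $c=1$, its real points form a sphere. Suitable $a$ and
$c$ also exist in every $p$-adic field, and there the constant class
$a$ is an oval.

We do not claim a Hasse principle for the condition $c_d(E)=0$ itself.
Nor do we give a complete criterion for bundles which are not
relatively orientable.

\subsection{Methods and earlier work}
As in \cite{AL,AnF}, the starting point is the Euler class in the
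Chow--Witt group of zero-cycles. Once $c_d(E)=0$, what remains of it is
governed by the group
\[
  SK_1(X)=\coker\Bigl(\bigoplus_{C}K_2(k(C))\to\bigoplus_{x}k(x)^*\Bigr)
\]
of higher class field theory. Here $C$ runs through the integral curves
and $x$ through the closed points of $X$. The main step is the
following description of this group.

\begin{theorem}\label{dual}
  Let $X$ be a smooth quasi-projective variety over a $p$-adic field,
  and let $n\ge1$. Then $\Ov_n(X)$ is finite. Evaluation at closed
  points, followed by local reciprocity, gives an isomorphism
  \[
    \Ov_n(X)\cong\Hom(SK_1(X),\ZZ/n).
  \]
\end{theorem}

For curves this is essentially S.~Saito's class field theory \cite{Sa},
and Ducros \cite{Du} studied sheaves like $\cR_n$ on analytic curves.
In higher dimension, $SK_1(X)/n$ has been related to Kato homology and
dual complexes by Jannsen and Saito \cite{JS} and by Forr\'e \cite{Fo},
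under assumptions on the model or on $n$. In 2013 Thuillier announced
an approach to Kato's conjectures through Berkovich spaces.

Our proof of Theorem \ref{dual} is direct. It adapts the method of
Wiesend \cite{Wi}, see also \cite{Dr}, of recovering a covering from
its restrictions to curves. Wild ramification is avoided by the
familiar device of multiplying a group action with a free one. Theorem
\ref{hasse} rests in addition on Jannsen's cohomological Hasse
principle \cite{Ja}. The forms $P_{a,j}$ are of the kind used by Mohan
Kumar \cite{MK}, and the numbers $13$, $17$, $5$ come from the classical
counterexample to the Hasse norm principle \cite[Exercise 5]{CF}.

\section{Verification of Theorem \ref{examples}}\label{verify}
We first recall the Euler class, see \cite{Fa20,KW}. The Chow--Witt
group of zero-cycles is
\[
  \CHW_0(X)=\coker\Bigl(\bigoplus_C K_1^{MW}(k(C),\omega_C)\to
  \bigoplus_x GW(k(x))\Bigr).
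\]
The map takes residues on the normalization of $C$ and then applies
trace transfers. The Euler class of a relatively oriented bundle is
$e(E)=\sum_{s(x)=0}\langle J_x\rangle\in\CHW_0(X)$. It is independent of
$s$ and lifts $c_d(E)$. Without a relative orientation it lies in a
twisted version of this group. In either case Morel's criterion states:
\begin{equation}\label{morel}
  E\text{ has a nowhere vanishing section}\iff e(E)=0.
\end{equation}
See Section \ref{app} for references. We also use the residue theorem
\cite{GHKS}. For a smooth projective curve $\bar C$ and
$q\in W(k(\bar C),\omega_{\bar C})$ it says that
\begin{equation}\label{res}
  \sum_{y\in\bar C}\Tr_{k(y)/k}\partial_yq=0\quad\text{in }W(k).
\end{equation}

Let $F$ be a form of even degree $m$ in $x_0,\dots,x_d$, let $c\ne0$,
and let $X$ be the hypersurface $F=c$. By Euler's identity $X$ is
smooth, and every nonzero $w\in k^{d+1}$ gives a vector field
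\[
  v_w=w-\frac{\partial_wF}{mc}\,(x_0,\dots,x_d)
\]
on $X$. Its zeros are the points of $X$ on the line spanned by $w$. So
$X$ can be combed if $F$ has a nontrivial zero over $k$.

\begin{lemma}\label{norms}
  Let $d$ be even, and suppose that $F(0,\dots,0,1)=c/b$ with
  $b\in k^*$. Let $K_1,\dots,K_r$ be quadratic extensions of $k$ such
  that the residue field of each closed point of $\{F=0\}\subset\PP^d$
  contains one of them. If $X$ can be combed, then
  $-b\in N(K_1^*)\cdots N(K_r^*)$.
\end{lemma}
\begin{proof}
  Take $w=(0,\dots,0,1)$. The zero scheme of $v_w$ is the spectrum of
  $A=k[x_d]/(x_d^m-b)$. At these points $x_0,\dots,x_{d-1}$ are local
  coordinates, and the Jacobian is the square $(-1/x_d)^d$. So the
  transfer to $W(k)$ of the cycle representing $e(T_X)$ is the trace
  form of $A$. This is Witt equivalent to $\langle m,mb\rangle$.

  If $e(T_X)=0$, the cycle is a sum of residues along curves in $X$.
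  The points at infinity of these curves map to $\{F=0\}$. By
  \eqref{res}, the form $\langle m,mb\rangle$ is then a sum of forms
  $\Tr_{K_i/k}\langle\lambda\rangle$ in $W(k)$. For $K_i=k(\sqrt a)$,
  this binary form has signed discriminant $N(\lambda\sqrt a)$. Squares
  are norms, so the claim follows by comparing signed discriminants.
\end{proof}

If $a$ is not a square in a field, then by induction $P_{a,d}$ has no
nontrivial zero there. If $a$ is a square, then $(\sqrt a,1,0,\dots,0)$
is a zero. Furthermore, $P_{a,d}(0,\dots,0,1)=-a$.

In (a) we have $-b=(-c)/(-a)$. Since $-a$ is a norm from $k(\sqrt a)$
and $-c$ is not, Lemma \ref{norms} proves the claim.

In (b), one of $13$, $17$, $221$ is a square in each $\QQ_v$, so $X_v$
can be combed. Here $-b=5/221^2$. It remains to see that $5$ is not a
product of norms from the three quadratic fields. Let $S$ be the set of
places where $13$ is a square, and put
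$\varphi(u)=\prod_{v\in S}(17,u)_v$. For $v\in S$ we have
$(17,u)_v=(221,u)_v$. So $\varphi$ kills the norms from $\QQ(\sqrt{17})$
and $\QQ(\sqrt{221})$. For $v\notin S$ the symbol $(17,u)_v$ equals $1$
or $(13,u)_v$. By Hilbert reciprocity, $\varphi$ therefore also kills
the norms from $\QQ(\sqrt{13})$. Finally, $(17,5)_v=-1$ exactly for
$v=5,17$, and of these only $17$ lies in $S$. Thus $\varphi(5)=-1$.
\qed

\section{The proof of Theorem \ref{dual}}\label{cft}
In this section $k$ is a $p$-adic field with valuation ring $O$ and
residue field $\FF_q$. Put $\Lambda=\ZZ/n$. Varieties need not be smooth
or affine. The generic fibers of $O$-schemes $\cY$, $\cZ,\dots$ are
written $Y$, $Z,\dots$. We use the Leray sequence
\begin{equation}\label{leray}
  0\to H^1(X^\an,\Lambda)\to H^1_{\text{\'et}}(X,\Lambda)\to
  H^0(X^\an,\cR_n)\to H^2(X^\an,\Lambda)
\end{equation}
for projective $X$, in which the outer terms are topological
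cohomology. These terms are finite by \cite[Chapter 14]{HL}. Hence
$H^0(X^\an,\cR_n)$ is finite.

\subsection{Admissible families}
Let $X$ be projective. Consider families $\chi=(\chi_x)$ indexed by the
closed points, with $\chi_x\in H^1(k(x),\Lambda)$. They can be pulled
back along morphisms. If $\sigma\in\Gal(\bar k/k)$ fixes
$x\in X(\bar k)$, write $\chi(x,\sigma)$ for the value of the
corresponding character on $\sigma$. Call $\chi$ \emph{admissible} if
its pullback to any smooth curve $C\to X$ consists of the restrictions
of one class in $H^1_{\text{\'et}}(C,\Lambda)$. It suffices to test
projective curves.

By local class field theory, families are the same as homomorphisms
$\bigoplus k(x)^*\to\Lambda$. The admissible ones are exactly those
which factor through $SK_1(X)$. Indeed, for a smooth projective curve
$C$ the Merkurjev--Suslin theorem embeds $SK_1(C)/n$ into
$H^3_{\text{\'et}}(C,\mu_n^{\otimes2})$. This group is dual to
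$H^1_{\text{\'et}}(C,\Lambda)$, compatibly with reciprocity \cite{Sa}.

Every section of $\cR_n$ on $X^\an$ gives an admissible family. This
follows from \eqref{leray} for curves, whose Berkovich spaces have
dimension $1$. Our task is to prove the converse.

\subsection{Three tools}\leavevmode
\begin{itemize}
\item[(A)] Let a finite group $G'$ act faithfully on an integral
  projective flat $O$-scheme $\cX$. By de Jong \cite[5.13, 5.15]{dJ},
  there are an integral regular projective $O$-scheme $\cY$ with a
  faithful action of a finite group $G$, a surjection $G\to G'$, and an
  equivariant alteration $\cY\to\cX$ with $k(Y)^G=k(X)^{G'}$. Moreover,
  each irreducible component $Y_0$ of the reduced special fiber is
  regular, and each $gY_0$ equals $Y_0$ or is disjoint from it.
\item[(B)] Let $\cV\subset\mathbb A^G_O$ be the open subscheme on which
  all differences of two distinct coordinates are invertible. It is
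  smooth, its special fiber $V_0$ is geometrically integral, and $G$
  acts freely on it by permuting the coordinates. So for every subgroup
  $H\subset G$, the quotient $(\cY\times\cV)/H$ is regular, and the
  quotient map is \'etale.
\item[(C)] Let $w$ be a closed point in the special fiber of a regular
  flat $O$-scheme $\cZ$ of finite type. Then $w$ lifts to a point
  $\Spec O_L\to\cZ$, where $L/k$ is finite with the same residue field
  as $w$, and the generic point lies in a prescribed dense open set. To
  see this, note that a regular local ring of dimension $\ge2$ has
  infinitely many regular principal divisors, and that a nonzero
  function vanishes on only finitely many. Cut down to dimension $1$
  and complete.
\end{itemize}

\subsection{Closed points determine a section}
\begin{lemma}\label{dense}
  Let $X$ be any $k$-variety, and let $s$ be a section of $\cR_n$ on an
  open subset $W\subset X^\an$. If $s$ vanishes at all closed points in
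  $W$, then $s=0$.
\end{lemma}
\begin{proof}
  Suppose that $s_\xi\ne0$. Replace $X$ by the Zariski closure of
  $\xi$, so that $\HH(\xi)$ is the completion of $k(X)$. By Krasner's
  lemma, after shrinking $X$ there are an integral affine \'etale
  Galois cover $U\to X$ and a point $\eta$ over $\xi$ such that $s_\xi$
  is a character $\psi$ of the stabilizer $G_\eta$. Let $W'$ be a small
  $G_\eta$-stable open neighborhood of $\eta$. Then $W'/G_\eta$ is a
  neighborhood of $\xi$, on which $s$ is obtained from the torsor
  $W'\to W'/G_\eta$ through $\psi$. Pick $g\in G_\eta$ with
  $\psi(g)\ne0$. It suffices to find a closed point in $W'$ which is
  fixed by $g$.

  After shrinking again, there are finitely many regular functions
  $f_i$ on $U$ with $\eta\in\{|f_i|<1\text{ for all }i\}\subset W'$.
  Choose a projective model of $k(U)$ over $O$ on which $g$ acts and on
  which the $f_i$ are morphisms to $\PP^1_O$. Apply (A) with
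  $G'=\langle g\rangle$. The kernel of $G\to G'$ permutes the points of
  $Y^\an$ over $\eta$ transitively. So one of these points is fixed by
  a lift $h$ of $g$. Let $R$ be the closure of its reduction. Then $R$
  is stable under $H=\langle h\rangle$, and all $f_i$ vanish on $R$.

  The group $H$ acts freely on the integral variety $R\times V_0$ over
  $\FF_q$. By Chebotarev's theorem, some closed point of
  $(R\times V_0)/H$ has a Frobenius element generating $H$. Lift it by
  (C) to $(\cY\times\cV)/H$, with generic point in the open set where
  the map from $Y$ to $U$ is defined. Its preimage in $Y\times V$ is a
  single closed point. The image of this point in $U$ is fixed by $g$
  and satisfies $|f_i|<1$.
\end{proof}

\subsection{Killing an admissible family}
\begin{lemma}\label{kill}
  Let $\chi$ be admissible on $X$, and let $T\to X$ be a morphism from
  an integral variety. There is a dominant generically finite morphism
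  $T'\to T$ from an integral variety such that $\chi|_{T'}=0$.
\end{lemma}
\begin{proof}
  Use induction on $\dim T$, the case of dimension $0$ being clear.
  After a finite extension of $k(T)$, we may replace $T$ by the total
  space of a smooth projective curve $f\colon T\to S$ with geometrically
  connected fibers and a section $e$. Here we use that $X$ is
  projective. By induction we may assume that $e^*\chi=0$.

  After a further base change of $S$, each element of the finite group
  $H^1$ of the geometric generic fiber is the restriction of a class
  $\alpha_i\in H^1_{\text{\'et}}(T,\Lambda)$. We can arrange that
  $e^*\alpha_i=0$. By smooth proper base change, the $\alpha_i$ exhaust
  $H^1$ of every geometric fiber.

  Let $s\in S$ be a closed point. On the fiber $T_s$, the family $\chi$
  is given by a class which vanishes at $e(s)$. Such a class is
  determined by its restriction to the geometric fiber. So it is the
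  restriction of some $\alpha_i$. Take for $T'$ a connected component
  of the fiber product of the torsors $\alpha_i$.
\end{proof}

Note that if the pullback of $\chi$ to a smooth variety vanishes on a
dense open set, then it vanishes everywhere. For each closed point $y$
lies on a smooth curve $C$ which meets the open set, and an \'etale
class on $C$ is locally constant on $C(k(y))$.

\subsection{One character for each component}
\begin{lemma}\label{tube}
  Let $(\cY,G)$ be as in {\rm(A)}, and let $Y\to X$ be a $G$-invariant
  morphism. Let $\chi$ be an admissible family on $X$ with $\chi|_Y=0$.
  Let $Y_0$ be a component of the special fiber, with stabilizer $G_0$.
  Then there is a character $\psi\colon G_0\to\Lambda$ with the
  following property.

  Suppose that $y\in Y(\bar k)$ specializes into $Y_0$ and has image
  $x\in X(\bar k)$, and that $\sigma y=gy$ with
  $\sigma\in\Gal(\bar k/k)$ and $g\in G$. Then $g\in G_0$ and
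  $\chi(x,\sigma)=\psi(g)$.
\end{lemma}
\begin{proof}
  Set $\cZ=(\cY\times\cV)/G_0$ and $Z_0=(Y_0\times V_0)/G_0$. Then
  $\cZ$ is regular, $Z_0$ is an integral regular divisor on it, and
  $\chi$ pulls back to $Z$. A point $z\colon\Spec O_L\to\cZ$ has a
  monodromy $\rho_z\colon\Gal(\bar k/L)\to G_0$, defined up to
  conjugation. We first construct $\psi$ such that
  \begin{equation}\label{claim}
    \chi_z=\psi\circ\rho_z\quad\text{for all $z$ whose closed point
    lies in }Z_0.
  \end{equation}

  The cover $Y_0\times V_0\to Z_0$ is connected. By Chebotarev's
  theorem and (C), there are points $z_1,\dots,z_r$ specializing into
  $Z_0$ whose Frobenius elements represent all conjugacy classes of
  $G_0$. Let $z$ be any further point specializing into $Z_0$. By Lemma
  \ref{bertini} below, $z,z_1,\dots,z_r$ lie on a regular
  two-dimensional scheme $\cC\to\cZ$, and their closed points lie on a
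  regular integral curve $B\subset\cC$ in the special fiber. Let
  $\cC'\to\cC$ and $B'\to B$ be the induced \'etale $G_0$-covers. The
  monodromy group of $B'\to B$ meets every conjugacy class of $G_0$. So
  it is all of $G_0$, and $B'$ is connected.

  On the smooth curve $C$, the family $\chi$ is given by a class
  $\alpha\in H^1_{\text{\'et}}(C,\Lambda)$. As $C'\to X$ factors through
  $Y$, the class $\alpha$ vanishes at all closed points of $C'$. By
  Lemma \ref{dense} it vanishes in $H^1(\HH(\zeta),\Lambda)$ for all
  $\zeta\in C'^{\an}$. In particular, it splits completely at the
  discrete valuations given by the components of the special fiber of
  $\cC'$.

  Since $\cC'\to\cC$ is \'etale, $\alpha$ is thus unramified in
  codimension $1$ on $\cC$. By purity of the branch locus it extends to
  $\cC$. Its restriction to $B$ becomes trivial on $B'$, so it is given
  by a character $\psi$ of $G_0$. An \'etale class on $\Spec O_L$ is
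  determined by the closed point. Hence \eqref{claim} holds for
  $z,z_1,\dots,z_r$. The equations for $z_1,\dots,z_r$ already determine
  $\psi$. So $\psi$ does not depend on $z$, and \eqref{claim} is proved.

  Now let $\sigma y=gy$ as in the statement. Then $g$ fixes the closed
  point of $Y_0$ to which $y$ specializes, so $g\in G_0$ by (A). If
  $\tau$ fixes $y$, then $\chi(x,\tau)=0$, because $\chi|_Y=0$. So we
  may replace $\sigma$ by $\sigma\tau$. In this way we arrange that
  $\sigma$ acts on $\bar\FF_q$ as the $q^f$-th power map, where $f$ is
  a positive integer with $q^f>|G|^2$.

  The solutions of $\sigma v=gv$ in $\bar\FF_q^{\,G}$ form an
  $\FF_{q^f}$-structure on this vector space. A hyperplane contains at
  most a fraction $q^{-f}$ of them. Hence some solution has pairwise
  distinct coordinates. Its Teichm\"uller lift is an integral point $v$
  of $\cV$ with $\sigma v=gv$. The image $z$ of $(y,v)$ in $\cZ$ is
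  fixed by $\sigma$, specializes into $Z_0$, and has
  $\rho_z(\sigma)=g$. By \eqref{claim} we get
  $\chi(x,\sigma)=\chi(z,\sigma)=\psi(g)$.
\end{proof}

\subsection{End of the proof}
Let $X$ be smooth, projective and connected, and let $\chi$ be
admissible. By Lemma \ref{kill}, a finite Galois extension of $k(X)$
kills $\chi$ on a dense open set. Normalize a projective model of $X$
in this extension and apply (A). We get $(\cY,G)$ with $\chi|_Y=0$,
such that $X_1=Y/G\to X$ is birational.

Let $Y_0$, $G_0$, $\psi$ be as in Lemma \ref{tube}, and put
$N=\ker\psi$. The set $\Omega\subset Y^\an$ of points reducing into
$Y_0$ is open. It is stable under $G_0$ and disjoint from its other
translates. So $\Omega/G_0$ is an open subset of $X_1^\an$.

Lemma \ref{tube} with $\sigma=1$ shows that $G_0/N$ acts freely on the
$\bar k$-points of $\Omega/N$. Closed points are dense in the
analytification of each fixed subvariety of $Y/N$, so these
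subvarieties miss $\Omega/N$ entirely. Thus $\Omega/N\to\Omega/G_0$ is
an \'etale $G_0/N$-torsor. Through $\psi$ it defines a section of
$\cR_n$, whose value at each closed point $x$ is $\chi_x$ by Lemma
\ref{tube}. As $Y_0$ varies, the sets $\Omega/G_0$ cover $X_1^\an$. By
Lemma \ref{dense} the sections glue. So $\chi$ comes from a section on
$X_1^\an$.

By Hironaka's theorem, some composite $X_2\to X$ of blow-ups in smooth
centers factors through $X_1$. For one such blow-up $b\colon X'\to X$ we
claim that
\begin{equation}\label{blow}
  H^0(X^\an,\cR_n)=H^0(X'^{\an},\cR_n).
\end{equation}
Indeed, $b$ is a map of compact Hausdorff spaces, and its fiber over
$\xi$ is the Berkovich space of a projective space over $\HH(\xi)$.
This fiber is contractible \cite[6.1.5]{B90}. By \eqref{leray}, applied
over $\HH(\xi)$, the stalk of $b_*\cR_n$ at $\xi$ is
$H^1_{\text{\'et}}(\PP^r_{\HH(\xi)},\Lambda)=H^1(\HH(\xi),\Lambda)$. This
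proves \eqref{blow}.

So our section, pulled back to $X_2$, descends to $X$. It has the values
$\chi_x$, since each closed point of $X$ has a preimage in $X_2$ with
the same residue field. Together with Lemma \ref{dense}, this proves
Theorem \ref{dual} for projective $X$.

In general write $X=\bar X\setminus D$ with $\bar X$ smooth and
projective. The characters of $SK_1(X)$ are the admissible families on
$\bar X$ which vanish at the closed points of $D$. By Lemma \ref{dense}
for $D$, they correspond to the sections on $\bar X^\an$ which vanish
on $D^\an$. These are the elements of $\Ov_n(X)$. \qed

\section{The proof of Theorem \ref{local} and Corollary \ref{cor}}
Again $X$ is smooth and affine of dimension $d\ge2$. Let $I^j$ denote
the powers of the fundamental ideal of the Witt ring, and put
\[
  B_j(X)=\coker\Bigl(\bigoplus_CI^{j+1}(k(C),\omega_C)\to
  \bigoplus_xI^j(k(x))\Bigr)=H^d(X,\mathbf I^{d+j}(\omega_X)).
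\]
The rank and the signed discriminant give exact sequences
\begin{gather}
  B_1(X)\to\CHW_0(X)\to\CH_0(X)\to0,\label{seq1}\\
  B_2(X)\to B_1(X)\to SK_1(X)/2\to0.\label{seq2}
\end{gather}
They remain exact if $B_j$ and $\CHW_0$ are twisted by a line bundle.

\begin{lemma}\label{b2}
  If $k$ is a $p$-adic field or a totally imaginary number field, then
  $B_2(X)=0$, for any twist.
\end{lemma}
\begin{proof}
  A closed point $x$ lies on a curve in $X$ which is smooth at $x$. Its
  normalization $C$ is affine, so $H^4_{\text{\'et}}(C,\ZZ/2)=0$. Hence
  the residue map $H^3(k(C),\ZZ/2)\to\bigoplus_{y\in C}H^2(k(y),\ZZ/2)$
  is surjective. Now $I^3(k(C))$ maps onto the source, and
  $I^2(k(y))=H^2(k(y),\ZZ/2)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
  Finiteness is part of Theorem \ref{dual}. For an oval $\chi$ define
  \[
    i_\chi\colon\bigoplus_xGW(k(x))\to W(k),\qquad
    (q_x)\mapsto\sum_x\Tr_{k(x)/k}(q_x\otimes\langle1,-\chi_x\rangle).
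  \]
  We check that $i_\chi$ factors through $\CHW_0(X)$. Let $C\subset X$
  be an integral curve with smooth projective model $\bar C$. Extend
  $\chi$ by zero to the points at infinity. It is then given by a class
  in $H^1_{\text{\'et}}(\bar C,\ZZ/2)$. This class is represented by a
  function $a\in k(C)^*$ which at each $y\in\bar C$ is a square times a
  unit with residue class $\chi_y$. For $q\in W(k(C),\omega_C)$ we have
  \[
    \partial_y(q\otimes\langle1,-a\rangle)
    =\partial_y(q)\otimes\langle1,-\chi_y\rangle,
  \]
  and this is zero for $y$ at infinity. So \eqref{res} shows that
  $i_\chi$ kills the relations coming from $C$.

  Therefore $\ind_\chi(E)=i_\chi(e(E))$ is independent of $s$. The
  conditions of the theorem are necessary, by \eqref{morel}.

  By \eqref{seq2} and Lemma \ref{b2} we have $B_1(X)=SK_1(X)/2$. Let
  $q\in I(k(x))$ have signed discriminant $u$. Then
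  $q\otimes\langle1,-\chi_x\rangle\in I^2(k(x))\cong\ZZ/2$ is the Hilbert
  symbol $(u,\chi_x)$. The transfer $I^2(k(x))\to I^2(k)$ is bijective,
  since it is the corestriction on the $2$-torsion of the Brauer
  groups. So on $B_1(X)$ the map $i_\chi$ is exactly the character
  attached to $\chi$ in Theorem \ref{dual}. By that theorem, these
  characters separate the elements of $B_1(X)$. In particular,
  \begin{equation}\label{inj}
    B_1(X)=SK_1(X)/2\to\CHW_0(X)\quad\text{is injective.}
  \end{equation}
  If $c_d(E)=0$, then $e(E)$ comes from some $\epsilon\in B_1(X)$ by
  \eqref{seq1}. If moreover all indices vanish, then $\epsilon=0$. Now
  apply \eqref{morel}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
  (a) By Theorem \ref{dual} we have $SK_1(X)/2=0$. So every twist of
  $B_1(X)$ vanishes, and $c_d(E)=0$ implies $e(E)=0$.

  (b) Fasel \cite{Fa11} identifies van der Kallen's group
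  $\Um_{d+1}/E_{d+1}$ of unimodular rows with
  $H^d(X,\mathbf K^{MW}_{d+1})$. By Lemma \ref{b2} this is $SK_1(X)$. The
  class of a row $(a_0,\dots,a_d)$ in general position is, up to a
  universal sign, the function $a_0$ on the finite scheme
  $a_1=\dots=a_d=0$. So $d!$ times this class is represented by
  $(a_0^{d!},a_1,\dots,a_d)$, which is completable by Suslin's theorem
  \cite{Su}. By \cite{vdK}, the set $\Um_{d+1}/\SL_{d+1}$ is a quotient
  group of $\Um_{d+1}/E_{d+1}$. Hence it is a quotient of $SK_1(X)/d!$.
  By Bass' cancellation theorem, every stably free module of rank $d$
  comes from a row of length $d+1$. Now apply Theorem \ref{dual}.

  (c) The components of $\bar X^\an$ and $D^\an$ are contractible
  \cite[5.2]{B99}. By \eqref{leray}, $\Ov_n(X)$ is the kernel of
  $H^1_{\text{\'et}}(\bar X,\ZZ/n)\to H^1_{\text{\'et}}(D,\ZZ/n)$. This
  kernel is a quotient of $H^1_{\text{\'et},c}(X,\ZZ/n)$, which vanishes
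  because $X$ is smooth and affine of dimension $\ge2$. The statement
  about rows follows from the proof of (b).
\end{proof}

Theorem \ref{local} explains why Zannier's sphere can be combed over
every $p$-adic field $k$. Its projective closure and $\PP^2$ have a
common blow-up, by stereographic projection. So by \eqref{blow} every
oval is a constant $a\in k^*/k^{*2}$. If $a$ is not a square, choose a
quadratic extension $L\ne k(\sqrt a)$. The conic at infinity has an
$L$-point, and $a$ is not a square in $L$. So the support of $a$ is not
compact in the affine sphere. Over $\RR$ there is no such $L$.

\section{The proof of Theorem \ref{hasse}}
In this section $k$ is a number field, $X$ is as in Theorem
\ref{hasse}, and $H^m(X)$ denotes \'etale cohomology with coefficients
$\ZZ/2$. Let $\mathcal H^j$ be the associated Zariski sheaves. By
Bloch--Ogus theory,
\[
  SK_1(X)/2=H^d(X,\mathcal H^{d+1}),\qquad
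  KH_a(X)=H^{d-a}(X,\mathcal H^{d+2}).
\]
Here $KH_a$ is the homology of Kato's complex, whose term in degree $a$
is $\bigoplus_{\dim x=a}H^{a+2}(k(x))$. That complex is defined for
every variety.

\begin{lemma}\label{kh}
  The map $KH_2(X)\to\prod_vKH_2(X_v)$ is injective. If $D$ is smooth,
  then $KH_2(X_v)=0$ for almost all $v$.
\end{lemma}
\begin{proof}
  For a $k$-variety $T$, let $K(T)$ be the cone of the map from the
  Kato complex of $T$ to the direct sum of the Kato complexes of the
  $T_v$. Let $T$ be smooth, projective and connected. By Jannsen's
  theorem \cite{Ja}, the homology of $K(T)$ is then $\ZZ/2$ in degree
  $0$, given by the sum of the local invariants, and zero otherwise.
  Mayer--Vietoris for the components of $D$ gives
  $H_a(K(D))=H_a(\Delta,\ZZ/2)$. Localization gives
  $H_3(K(X))=H_2(K(D))$, which is zero in both cases (a) and (b). This
  proves injectivity.

  Let $D$ be smooth, and let $v$ be an odd place at which $\bar X$ and
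  $D$ have good reduction. By Kerz and Saito \cite[Theorem 8.1]{KS}, the
  Kato homology of $\bar X_v$ and $D_v$ vanishes in positive degrees. So
  $KH_2(X_v)=0$ by localization.
\end{proof}

\begin{lemma}\label{sk}
  The map $SK_1(X)/2\to\prod_vSK_1(X_v)/2$ is injective.
\end{lemma}
\begin{proof}
  Let $\pi$ be the map from the \'etale to the Zariski site, and put
  $Q_j=\tau_{\ge j}R\pi_*\ZZ/2$ and $A(X)=\mathbb H^{2d}(X,Q_{d+2})$. We
  have exact sequences
  \begin{gather}
    H^{2d}(X)\to A(X)\to SK_1(X)/2\to H^{2d+1}(X),\label{bo1}\\
    \mathbb H^{2d-1}(X,Q_{d+3})\to KH_2(X)\to A(X)\to
    \mathbb H^{2d}(X,Q_{d+3}),\label{bo2}
  \end{gather}
  and likewise for each $X_v$.

  For $j\ge d+3$, the sheaf $\mathcal H^j$ vanishes on $X_v$ unless $v$
  is real. Both $H^i(X,\mathcal H^j)$ and
  $\prod_vH^i(X_v,\mathcal H^j)$ are then identified with
  $\prod_{v\text{ real}}H^i(X(k_v),\ZZ/2)$, see \cite[\S19]{Sch}. So the
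  outer terms of \eqref{bo2} map bijectively to the products of their
  local versions. By Lemma \ref{kh} and the four lemma,
  \begin{equation}\label{ainj}
    A(X)\to\prod_vA(X_v)\quad\text{is injective.}
  \end{equation}

  Let $S$ be a finite set of places containing the archimedean ones.
  For a finite Galois module $M$, the map
  $H^i(k,M)\to\prod_{v\in S}H^i(k_v,M)$ is surjective for $i=2$ and
  bijective for $i\ge3$ \cite[I.4.10, I.4.16]{Mi}. The affine variety
  $X_{\bar k}$ has no cohomology above degree $d$. Hence
  \[
    H^m(X)\to\prod_{v\in S}H^m(X_v)
  \]
  is surjective for $m\ge d+2$ and injective for $m\ge d+3$. This
  applies to $m=2d$ and $m=2d+1$, respectively.

  Choose $S$ so that $H^{2d}(X_v)\to A(X_v)$ is zero for $v\notin S$.
  This is possible. If $d\ge3$, the source vanishes at all finite
  places. If $d=2$, the target is $KH_2(X_v)$ at finite places, and it
  vanishes for almost all $v$ by Lemma \ref{kh}.

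  Now let $\epsilon\in SK_1(X)/2$ be locally trivial. Its image in
  $H^{2d+1}(X)$ vanishes, so it comes from some $t\in A(X)$. Each $t_v$
  comes from $H^{2d}(X_v)$. Thus $t_v=0$ for $v\notin S$. After changing
  $t$ by an element of $H^{2d}(X)$, the same holds for all $v$. Then
  $t=0$ by \eqref{ainj}, and so $\epsilon=0$.
\end{proof}

For each real place $v$ and each compact component of $X(k_v)$, the sum
of the signatures at the points of that component is a homomorphism
$\CHW_0(X_v)\to\ZZ$. We call these the \emph{signatures} of a class.

\begin{lemma}\label{sign}
  An element of $B_2(X)$ whose signatures all vanish is zero.
\end{lemma}
\begin{proof}
  By Lemma \ref{b2} we may assume that $k'=k(\sqrt{-1})$ is different
  from $k$. The function fields of $X_{k'}$ have cohomological
  $2$-dimension at most $d+2$. By Jacobson's theorem \cite{Jac}, the
  signature therefore identifies $\mathbf I^{d+3}$ with the direct image
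  of the constant sheaf $\ZZ$ on the real spectrum. It turns the twist
  by $\omega_X$ into the twist by the orientation sheaf. By Poincar\'e
  duality, the signatures are thus injective on $B_3(X)$.

  Let $\beta\in B_2(X)$ have zero signatures. Then its product with
  $2=\langle1,1\rangle$ vanishes in $B_3(X)$. For a field $F$ and
  $F'=F\otimes_kk'$, we use the exact sequence \cite[40.3]{EKM}
  \[
    I^j(F')\xrightarrow{\Tr}I^j(F)\xrightarrow{2}I^{j+1}(F)\to
    I^{j+1}(F').
  \]
  For the function field $F$ of a curve it shows that
  $I^4(F)=2I^3(F)$. So $\beta$ has a representative $(\beta_x)$ with
  $2\beta_x=0$ for all $x$. By the same sequence each $\beta_x$ is a
  transfer. So $\beta$ comes from $B_2(X_{k'})$, which is zero by Lemma
  \ref{b2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{hasse}]
  Since $c_d(E)=0$, the class $e(E)$ comes from some
  $\epsilon\in B_1(X)$. By hypothesis its image in each $\CHW_0(X_v)$
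  vanishes. In particular, all signatures of $\epsilon$ are zero. We
  claim that the image of $\epsilon$ in each $SK_1(X_v)/2$ is zero.
  \begin{itemize}
  \item[(a)] For finite $v$ this follows from \eqref{inj}.
  \item[(b)] For complex $v$ the group is zero.
  \item[(c)] For real $v$ the group is
    $H^d(X_v,\mathcal H^{d+1})=H^d(X(k_v),\ZZ/2)$, see \cite{CTS}. It has
    one coordinate for each compact component. The coordinates of
    $\epsilon$ are half its signatures, taken modulo $2$.
  \end{itemize}
  By Lemma \ref{sk} and \eqref{seq2}, the element $\epsilon$ comes from
  $B_2(X)$. By Lemma \ref{sign} it is zero. Thus $e(E)=0$, and
  \eqref{morel} finishes the proof.
\end{proof}

\section{Appendix}\label{app}
We supply two facts used above.

The criterion \eqref{morel} is often stated for trivial determinant
only, as in \cite{AL}. The general case follows at once. By
\cite[\S8.2]{Mo}, \cite{AHW} and \cite{AsF}, a bundle $E$ of rank $d$
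has a natural obstruction class
$o(E)\in H^d(X,\mathbf K_d^{MW}(\det E^\vee))$, which vanishes if and
only if $E$ has a nowhere vanishing section. Its pullback to the
complement of the zero section of $E$ is zero. By localization and the
Thom isomorphism, $o(E)=\lambda\,e(E)$ for some
$\lambda\in H^0(X,\mathbf K_0^{MW})$. So $e(E)=0$ implies that a nowhere
vanishing section exists. The converse is clear.

The second fact is a Bertini lemma of a standard kind. The notation is
that of Section \ref{cft}.

\begin{lemma}\label{bertini}
  Let $\cZ$ be a regular quasi-projective flat $O$-scheme, and let $Z_0$
  be an integral regular divisor in its special fiber. Let
  $\Sigma=\coprod\Spec O_{L_i}\to\cZ$ be a nonempty finite set of points
  specializing into $Z_0$. Then this map factors through a closed
  immersion into a regular integral flat $O$-scheme $\cC\to\cZ$ of
  finite type and dimension $2$. Moreover, the special fiber of $\cC$
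  contains a regular integral curve $B$ through all closed points of
  $\Sigma$.
\end{lemma}
\begin{proof}
  After multiplying $\cZ$ and $Z_0$ by an affine space, we may assume
  that $\Sigma$ is a closed subscheme of $\cZ$ and that
  $\dim Z_0\ge1$. If $\dim Z_0=1$, take $B=Z_0$ and let $\cC$ be the
  connected component containing it. Otherwise embed $\cZ$ into
  $\PP^M_O$, and let $\bar Z_0$ be the closure of $Z_0$.

  The finite scheme $\Sigma\cap Z_0$ has embedding dimension at most
  $1$. By Poonen's theorem \cite[Theorem 1.2]{Po}, the forms over
  $\FF_q$ which vanish on it and cut out a smooth divisor on $Z_0$ have
  positive density. By \cite[Theorem 1.2]{CP}, the forms cutting out an
  irreducible divisor have density $1$. So there are forms $\bar f$ of
  arbitrarily large degree with both properties.

  The section $\bar f$ on $\bar Z_0$ and the zero section on $\Sigma$
  agree on the intersection. So they glue to a section on
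  $\bar Z_0\cup\Sigma$. By Serre vanishing, for large degree this lifts
  to a form $f$ over $O$. Since $Z_0$ is a Cartier divisor,
  $\cZ\cap\{f=0\}$ is regular along $Z_0\cap\{f=0\}$. Take the connected
  component of its regular locus which contains $Z_0\cap\{f=0\}$. It is
  integral and contains $\Sigma$, so it is flat over $O$. We have
  lowered the dimension by one and conclude by induction.
\end{proof}

\end{document}
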